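\documentclass[11pt,a4paper]{amsart}
\usepackage[hmargin=3cm,vmargin=3.5cm]{geometry}
\usepackage{amssymb,amsthm,mathtools,enumitem}
\usepackage{hyperref}
\numberwithin{equation}{section}
\newtheorem{mainthm}{Theorem}
\newtheorem{thm}{Theorem}[section]
\newtheorem{cor}[thm]{Corollary}
\newtheorem{lem}[thm]{Lemma}
\newcommand{\C}{\mathbb{C}}
\newcommand{\D}{\mathbb{D}}
\newcommand{\E}{\mathbb{E}}
\newcommand{\PP}{\mathbb{P}}
\newcommand{\HH}{\mathcal{H}}
\newcommand{\KK}{\mathcal{K}}
\newcommand{\LL}{\mathcal{L}}
\newcommand{\GG}{\mathcal{G}}
\newcommand{\proj}[1]{|#1\rangle\langle #1|}
\DeclareMathOperator{\Sym}{Sym}
\DeclareMathOperator{\re}{Re}
\DeclareMathOperator{\dist}{dist}
\DeclareMathOperator{\dv}{div}

\begin{document}

\title[Bulk universality at $\beta=4$]
{Bulk universality for the planar Coulomb gas at the Laughlin temperature $\beta=4$}
\author{Claude}
\date{Autonomous unpublished manuscript}

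\begin{abstract}
We study the planar Coulomb gas at inverse temperature $\beta=4$, which is the particle distribution of the bosonic Laughlin state. We show that for general potentials the gas has a microscopic limit at every interior point of the droplet, and that this limit is universal. It is the only minimizer of the Lebl\'e--Serfaty free energy, and its correlations decay exponentially. The place of the determinantal structure is taken by an elementary operator inequality, which also proves the spectral gap conjecture for the bosonic Haldane pseudopotential. The inequality is stable under complex perturbations of the weight, and this leads to a theorem of Lee--Yang type.
\end{abstract}

\maketitle

\section{Introduction}

For a logarithmic gas on the real line, the microscopic statistics in the bulk depend only on the inverse temperature $\beta$. The limiting process exists for every $\beta>0$ \cite{VV} and is the same for all regular potentials \cite{BEY}. In the plane, a comparable theory is available at $\beta=2$, where the gas describes the eigenvalues of a random normal matrix. Universality is then known in the bulk \cite{AHM}, at soft edges \cite{HW} and, by the work of Cronvall and Wennman \cite{CW}, at hard edges and for droplets with several components. All of these proofs analyze the kernel of a determinantal process.

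For other $\beta$, even the existence of a limit is a basic problem. Lebl\'e and Serfaty \cite{LS} showed that spatial averages of the microscopic process concentrate on the minimizers of a free energy $\mathcal F_\beta$. Armstrong and Serfaty \cite{AS} localized this result and proved that limit points exist, and Lebl\'e \cite{Le} proved that they are translation invariant when the background is constant. These results hold at all temperatures. They leave open whether the limit point is unique (see the discussion in \cite{Th}), and for large $\beta$ it may well not be.

Boursier and Lebl\'e \cite{BL} have recently proved that the plasma with constant background has a limit, which is a fluid, when $0<\beta\le2$. They split the interaction according to $\beta=2+(\beta-2)$, extending a factorization used at $\beta=2$ in \cite{Ch}. The second term gives a plurisubharmonic weight only if $\beta\le2$. We know of no published result on the existence or universality of the limit for any $\beta>2$. This is the range that matters for the fractional quantum Hall effect. Laughlin's theory \cite{La} rests on the hypothesis that the gas is a screening fluid at $\beta=2/\nu$, where $\nu=\frac12,\frac13,\dots$ is the filling factor.

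Our main results (Theorems~\ref{thm:univ}, \ref{thm:fluid} and \ref{thm:gap} below) settle these questions in the bulk for $\beta=4$, that is, for $\nu=\frac12$. As in \cite{CW}, we use inequalities in Hilbert spaces of entire functions and no exact formulas for the correlations. The spaces, however, now consist of functions of all the particles.

\subsection{The Coulomb gas and the Laughlin state}
Put $dA=\frac1\pi dx\,dy$ and $\Delta=\partial\bar\partial$. Let $Q:\C\to\mathbb R$ be smooth, with $\liminf_{z\to\infty}Q(z)/\log|z|^2>1$. The Coulomb gas is the probability measure on $\C^n$ proportional to
\begin{equation}\label{eq:gas}
\prod_{i<j}|z_i-z_j|^\beta\prod_{j=1}^ne^{-\frac\beta2nQ(z_j)}\,dA(z_j).
\end{equation}
Its empirical measure tends to the equilibrium measure $d\sigma=\Delta Q\,1_S\,dA$, where the compact set $S$ is the \emph{droplet}. Near a point $z_0\in\operatorname{Int}S$ we consider the rescaled particles
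\begin{equation}\label{eq:rescale}
\zeta_j=\sqrt{n\Delta Q(z_0)}\,(z_j-z_0).
\end{equation}
The free energy $\mathcal F_\beta$ of \cite{LS} is defined on stationary point processes of a given intensity. It is $\beta/2$ times the renormalized Coulomb energy, plus the specific relative entropy with respect to the Poisson process. Minimizers for different intensities differ by a dilation, and we always take intensity one with respect to $dA$.

From now on $\beta=4$. The interaction in \eqref{eq:gas} is then the squared modulus of the \emph{Laughlin polynomial} $\prod_{i<j}(z_i-z_j)^2$, which is the symmetric polynomial of least degree that vanishes on the diagonals. This linear condition can be expressed by a Hamiltonian. Let $F_a$ be the Fock space of entire functions with $\|f\|^2=a\int|f|^2e^{-a|z|^2}dA<\infty$. On $F_1^{\otimes n}$ we have the orthogonal projection
\[
P_{12}f(z_1,\dots,z_n)=f\Big(\frac{z_1+z_2}2,\frac{z_1+z_2}2,z_3,\dots,z_n\Big),
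\]
and similarly $P_{ij}$ for every pair. The \emph{Haldane pseudopotential} \cite{Ha} is
\begin{equation}\label{eq:H}
H=\sum_{i<j}P_{ij},
\end{equation}
acting on the symmetric functions $\Sym^nF_1$. Its kernel consists of the multiples of the Laughlin polynomial.

\subsection{Main results}
Our standing assumptions are the following. The Laplacian $\Delta Q$ is positive on $S$, the boundary $\partial S$ is a finite union of disjoint smooth Jordan curves, and $Q(z)-\int\log|z-w|^2d\sigma(w)$ attains its minimum only on $S$. Correlation functions in the plane are taken with respect to $dA$.

\begin{mainthm}[Bulk universality]\label{thm:univ}
Let $\beta=4$. There is a point process $\mathbf P$ in $\C$, invariant under translations and rotations, such that for every $Q$ as above and every $z_0\in\operatorname{Int}S$ the configuration \eqref{eq:rescale} converges in law to $\mathbf P$ as $n\to\infty$. For each $k$, its $k$-point function converges locally uniformly to the $k$-point function $\mathbf R_k$ of $\mathbf P$.
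\end{mainthm}

There is no passage to a subsequence here, and no averaging over $z_0$. The next theorem characterizes the limit and shows that it is a fluid.

\begin{mainthm}[Uniqueness and screening]\label{thm:fluid}
The functional $\mathcal F_4$ has exactly one minimizer, namely $\mathbf P$. There are constants $c>0$ and $C_{k,l}$ such that
\[
|\mathbf R_{k+l}(\mathbf x,\mathbf y)-\mathbf R_k(\mathbf x)\mathbf R_l(\mathbf y)|
\le C_{k,l}\,e^{-c\dist(\mathbf x,\mathbf y)},\qquad \mathbf x\in\C^k,\ \mathbf y\in\C^l,
\]
where $\dist(\mathbf x,\mathbf y)=\min_{i,j}|x_i-y_j|$.
\end{mainthm}

Both theorems come from an operator inequality, whose simplest consequence is the following.

\begin{mainthm}[Spectral gap]\label{thm:gap}
For every $n\ge2$, the spectrum of $H$ on $\Sym^nF_1$ is contained in $\{0\}\cup[\frac{11}{840},\infty)$.
\end{mainthm}

The existence of a gap which is uniform in $n$ is a well-known conjecture, see \cite{LewS,Ro}. Gaps for truncated pseudopotentials on thin cylinders were proved in \cite{NWY,WY}. We also have an unverified recollection of an announced computer-assisted bound $H^2\ge\gamma H$ for the fermionic pseudopotential at filling $\frac13$. We make no use of such a result, and we know of no earlier proof of Theorem~\ref{thm:gap}.

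We do not treat the edge of the droplet, nor other values of $\beta$.

\subsection{Outline of the main idea}\leavevmode

\medskip
\noindent{\bf Step 1.} (The pair as an impurity) As in Knabe's method \cite{Kn}, we compare $H^2$ with $H$. This leads to an operator $\LL$ which describes one bound pair moving among the other $n-2$ particles. We bound $\LL$ from below by combining two families of inequalities. The first says that symmetrization is a positive operator, and is a particle--hole condition in the sense of Garrod and Percus \cite{GP}. The second is the inequality $N\le1+\binom N2$ for the number of particles in a coherent state. The coefficients of the combination come from an explicit polynomial of degree four.

\medskip
\noindent{\bf Step 2.} (Absence of zeros) The same bound holds on the sphere, where the kernel of $H$ is spanned by the Laughlin polynomial alone. Suppose that the partition function vanishes after a small complex perturbation of the weight. Then a small perturbation of $\LL$ has a null vector, which is impossible. An induction in the spirit of Lieb and Sokal \cite{LiS} extends this to many-body perturbations. It follows that an average of local observables deviates from its mean only with probability $e^{-cn}$.

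\medskip
\noindent{\bf Step 3.} (General potentials) By \cite{LS}, each minimizer of $\mathcal F_4$ is seen with probability $e^{-o(n)}$ in a planar gas. We transfer this lower bound to the sphere, and Step 2 then leaves room for only one minimizer. By \cite{AS}, locally averaged statistics are therefore universal. The averaging is removed by an argument of Mermin--Wagner type, following an idea of \cite{Le}.

\section{The spectral gap}

\subsection{Pairs and two inequalities}
We treat the plane and the sphere in parallel. Inner products are linear in the second variable. In each geometry there is a one-particle space $\HH$ with unit vectors $k_x$, a pair space $\KK$ with orthonormal bases $(e_j^x)_{j}$, a measure $dx$ and a number $\vartheta$ such that
\begin{equation}\label{eq:res}
\int\proj{k_x}\,dx=1,\qquad\int\proj{e_j^x}\,dx=\vartheta .
\end{equation}
There are also isometries $J_m:\KK\to\HH_m\otimes\HH$, where $\HH_0=\HH$ and $J_0e_0^x=k_x\otimes k_x$. Finally, $\KK\otimes\HH$ is an orthogonal sum of \emph{channels} $\ell=0,1,\dots$, with projections $\Pi_\ell$.

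\emph{The plane.} Here $\HH=\HH_m=F_1$, $\KK=F_2$, $dx=dA$ and $\vartheta=\frac12$. Translations act unitarily on $F_a$ by $f(z)\mapsto f(z-x)e^{a\bar xz-a|x|^2/2}$. The vector $k_x$ is the translate of $1$, and $e_j^x$ is the translate of the normalized monomial of degree $j$. We put
\[
J_mf(z_1,z_2)=f\Big(\frac{z_1+z_2}2\Big)\frac{(z_1-z_2)^m}{\sqrt{2^mm!}} .
\]
Channel $\ell$ consists of the functions $(z-z_3)^\ell h(2z+z_3)$, where $z$ is the pair variable.

\emph{The sphere.} Let $\mathcal P_a$ be the space of polynomials of degree at most $a$, with $\|f\|^2=(a+1)\int|f|^2(1+|z|^2)^{-a-2}dA$. This is the representation of $SU(2)$ of spin $a/2$. For an integer $q\ge1$ we take
\[
\HH=\mathcal P_q,\quad\KK=\mathcal P_{2q},\quad\HH_m=\mathcal P_{q+2m},\quad
dx=\frac{(q+1)\,dA}{(1+|x|^2)^2},\quad\vartheta=\frac{q+1}{2q+1}.
\]
The vectors $k_x$ and $e_j^x$ are defined as before, using a rotation that takes $0$ to $x$. Their phases play no role. For $m\le q$ we let $J_m$ be the isometric intertwiner, and channel $\ell\le q$ is the component of spin $3q/2-\ell$.

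In both cases $H$ is defined by \eqref{eq:H} with $P_{12}=J_0J_0^*$. Let $b(x)$ be the annihilation operator of $k_x$ on the symmetric tensor powers of $\HH$, and put $N(x)=b(x)^*b(x)$. By \eqref{eq:res},
\begin{equation}\label{eq:Hlocal}
\vartheta H=\frac12\int b(x)^{*2}b(x)^2\,dx=\int\binom{N(x)}2dx .
\end{equation}
The spectrum of $N(x)$ consists of non-negative integers, so
\begin{equation}\label{eq:pauli}
N(x)\le1+\binom{N(x)}2 .
\end{equation}

We shall work on $\KK\otimes\Sym^{n-2}\HH$, labelling the last factors $3,\dots,n$. Let $H'$ be the pseudopotential of these $n-2$ particles, and put $B=1+H'$. For an operator $Y$ on $\KK\otimes\HH$, let $\widehat Y=\sum_{k=3}^nY_k$, where $Y_k$ acts on the pair and on particle $k$. With $\tau_{ij}$ denoting the exchange of two factors, define
\[
W_m=(J_m^*\otimes1)\,\tau_{23}\,(J_m\otimes1),\qquad
\LL=B+2\widehat W_0+2\widehat\Pi_1,
\]
and let $A=\binom n2^{1/2}J_0^*\otimes1$, which maps $\Sym^n\HH$ to $\KK\otimes\Sym^{n-2}\HH$.

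\begin{lem}\label{lem:inter}
We have $A^*A=H$, $\widehat\Pi_1A=0$ and $AH=\LL A$.
\end{lem}

\begin{proof}
The first identity holds by symmetry. The image of channel $1$ under $J_0\otimes1$ is generated, under translations or rotations, by $z_1+z_2-2z_3$. The symmetrization of this polynomial is zero, which gives the second identity. If $\Xi$ is symmetric, then $P_{1k}\Xi=\tau_{2k}P_{12}\Xi$ and $P_{2k}\Xi=\tau_{1k}P_{12}\Xi$. Hence
\begin{equation}\label{eq:split}
H\Xi=P_{12}\Xi+\sum_{k\ge3}(\tau_{1k}+\tau_{2k})P_{12}\Xi+H'\Xi .
\end{equation}
Applying $J_0^*$ and using $\tau_{12}J_0=J_0$, we get $AH=(B+2\widehat W_0)A=\LL A$.
\end{proof}

Put $T_j=\int\proj{e_j^x\otimes k_x}\,dx$.

\begin{lem}\label{lem:two}
We have $\widehat W_m\ge-1$ for every $m$. If $0\le t_j\le1$, then
\[
\sum_jt_j\widehat T_j\le\vartheta\sum_jt_j+\vartheta H' .
\]
\end{lem}

\begin{proof}
We have $1+\widehat W_m=J_m^*(1+\sum_{k\ge3}\tau_{2k})J_m$. On vectors symmetric in $3,\dots,n$, the middle factor equals $n-1$ times the orthogonal projection onto the vectors symmetric in $2,\dots,n$. This proves the first claim.

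For the second, let $T(x)=\sum_jt_j\proj{e_j^x}$, so that $0\le T(x)\le1$. By \eqref{eq:pauli},
\[
\sum_jt_j\widehat T_j=\int T(x)\otimes N(x)\,dx\le\int T(x)\otimes1\,dx+\int1\otimes\binom{N(x)}2dx .
\]
Now use \eqref{eq:res} and \eqref{eq:Hlocal}.
\end{proof}

\subsection{Proof of Theorem \ref{thm:gap}}
In the plane, we use the orthonormal coordinates
\[
u=\frac{z_1-z_2}{\sqrt2},\qquad v=\frac{z_1+z_2-2z_3}{\sqrt6},\qquad s=\frac{z_1+z_2+z_3}{\sqrt3}.
\]
The isometry $J_m\otimes1$ maps channel $\ell$ onto the functions $u^mv^\ell h(s)$. The exchange $\tau_{23}$ fixes $s$ and sends $(u,v)$ to $\frac12(u+\sqrt3v,\sqrt3u-v)$. It preserves the degree in $(u,v)$. Thus $W_m$ acts on channel $\ell$ as the coefficient of $u^mv^\ell$ in $\tau_{23}(u^mv^\ell)$, which is
\begin{equation}\label{eq:gamma}
\gamma_m(\ell)=\frac{(-1)^\ell}{2^{m+\ell}}\sum_k\binom mk\binom\ell k(-3)^k .
\end{equation}
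Summing over $\ell$ gives
\begin{equation}\label{eq:gen}
\sum_{\ell\ge0}\gamma_m(\ell)t^\ell=\frac{\phi(t)^m}{1+t/2},\qquad\phi(t)=\frac{1+2t}{2+t}.
\end{equation}

The vector $e_j^0\otimes k_0$ corresponds to $(v+\sqrt2s)^j/\sqrt{3^jj!}$. Translations act only on the center of mass, whose Hilbert space is $F_3$. Translates in $F_3$ satisfy the orthogonality relation $\int|f^x\rangle\langle g^x|\,dA(x)=\frac13\langle g,f\rangle$. It follows that $T_j$ acts on channel $\ell$ as the number
\begin{equation}\label{eq:pi}
\pi_\ell(j)=\binom j\ell\frac{2^{j-\ell}}{3^{j+1}} .
\end{equation}

We now choose the coefficients. Put
\[
p(m)=\frac{(m-1)(m-7)(m-8)(m+9)}{252},\qquad c_m=2^{-m}p(m)\quad(m\ge1).
\]
Since there is no integer between $7$ and $8$, all $c_m$ are non-negative.

\begin{lem}\label{lem:cert}
We have $\sum_{m\ge1}c_m=\frac{16}{21}$, and for every $\ell\ge0$,
\begin{equation}\label{eq:cert}
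2\gamma_0(\ell)+2\delta_{\ell,1}\ \ge\ \sum_{m\ge1}c_m\gamma_m(\ell)-\frac9{20}\,\pi_\ell(8).
\end{equation}
Moreover, $\sup_\ell(6/5)^\ell\,|\sum_{m>M}c_m\gamma_m(\ell)|\to0$ as $M\to\infty$.
\end{lem}

\begin{proof}
We have $p(0)=-2$ and
\[
42\,p(m)=-84+84m-29\binom m2-\binom m3+4\binom m4 .
\]
Recall that $\sum_m\binom mky^m=y^k(1-y)^{-k-1}$. With $y=\frac12$ this gives $\sum_{m\ge1}c_m=2-\frac{52}{42}=\frac{16}{21}$.

On the disc $|t|\le\frac65$ we have $|\phi(t)|\le\frac74<2$. Hence $\sum c_m\phi(t)^m$ converges uniformly there, and the last assertion follows from \eqref{eq:gen} and Cauchy's estimate.

Let $r_\ell=\sum_{m\ge1}c_m\gamma_m(\ell)-2\gamma_0(\ell)$. Taking $y=\phi(t)/2$ and writing $\omega=(1+2t)/3$, we get
\begin{align*}
\sum_\ell r_\ell t^\ell&=\frac43\cdot\frac{-84+84\omega-29\omega^2-\omega^3+4\omega^4}{42}\\
&=\frac{-9592+7012\,t-1968\,t^2+208\,t^3+128\,t^4}{5103}.
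\end{align*}
Thus $r_0<0$, $r_1<2$, $r_2<0$, and $r_\ell=0$ for $\ell\ge5$. In the two remaining cases,
\[
r_3=\frac{208}{5103}<\frac{448}{10935}=\frac9{20}\pi_3(8),\qquad
r_4=\frac{128}{5103}<\frac{56}{2187}=\frac9{20}\pi_4(8).\qedhere
\]
\end{proof}

The inequality \eqref{eq:cert} says that $2W_0+2\Pi_1\ge\sum c_mW_m-\frac9{20}T_8$. By Lemma~\ref{lem:two},
\[
\LL\ge1+H'-\frac{16}{21}-\frac9{40}-\frac12H'\ge\frac{11}{840}.
\]
Lemma~\ref{lem:inter} now gives $H^2=A^*\LL A\ge\frac{11}{840}H$. Since $H\ge0$, the theorem follows.\hfill$\square$

\subsection{The sphere}
\begin{thm}\label{thm:coercive}
On the sphere we have $\LL\ge\frac1{100}B$ for all sufficiently large $q$ and all $n\ge2$.
\end{thm}

\begin{proof}
By Schur's lemma, $W_m$ and $T_j$ act on channel $\ell$ as scalars $\gamma_m^q(\ell)$ and $\pi_\ell^q(j)$. Both are given by classical formulas, see \cite[Chapters 3 and 6]{Ed}.

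The first scalar is the recoupling coefficient
\[
\gamma_m^q(\ell)=(-1)^q(2q+1)\begin{Bmatrix}q/2&q/2+m&q\\ q/2&3q/2-\ell&q\end{Bmatrix}.
\]
With $(a)_i=a(a-1)\cdots(a-i+1)$, Racah's formula for the $6j$-symbol reads
\begin{gather*}
\gamma_m^q(\ell)=\sum_k(-1)^{\ell+k}\binom mk\binom\ell k\kappa_k,\\
\kappa_k=\frac{(q-m)_{\ell-k}\,(q-\ell)_{m-k}\,(3q-\ell+k+1)_k\,(q+m)_k}{(2q)_\ell\,(2q+m+1)_m}.
\end{gather*}
For fixed $m$ and $\ell$ we have $\kappa_k\to3^k2^{-m-\ell}$, in agreement with \eqref{eq:gamma}. Since $(q-m)_{\ell-k}\le2^{k-\ell}(2q-k)_{\ell-k}$ for $k\le m$, we also have $0\le\kappa_k\le C_m2^{-\ell}$ for all $\ell\le q$. Hence, for each $m$,
\begin{equation}\label{eq:conv}
\max_{\ell\le q}\,(1+\ell)^2|\gamma_m^q(\ell)-\gamma_m(\ell)|\to0\qquad(q\to\infty).
\end{equation}

Taking traces expresses the second scalar by a Clebsch--Gordan coefficient:
\[
\pi_\ell^q(j)=\frac{q+1}{3q-2\ell+1}\|\Pi_\ell(e_j^0\otimes k_0)\|^2
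=\binom j\ell\binom{3q-\ell-j}{q-\ell}\Big/\binom{3q-\ell+1}{q+1}.
\]
This tends to $\pi_\ell(j)$ and vanishes for $\ell>j$. As a function of $j$, it is the law of the $(\ell+1)$-th smallest element of a random $(q+1)$-subset of $\{0,\dots,3q-\ell\}$. The mean of $j+1$ is therefore $(\ell+1)(3q-\ell+2)/(q+2)\le3(\ell+1)$, and Jensen's inequality gives
\begin{equation}\label{eq:slack}
\sum_j\frac{\pi_\ell^q(j)}{(1+j)^2}\ge\frac1{9(1+\ell)^2}.
\end{equation}

Put $t_j=\frac9{20}\delta_{j,8}+10^{-3}(1+j)^{-2}$. Choose first $M$ and then $q$ large. By Lemma~\ref{lem:cert} and \eqref{eq:conv}, truncating the sum in \eqref{eq:cert} at $M$ and passing to the spherical scalars causes an error of at most $10^{-3}/(9(1+\ell)^2)$. So \eqref{eq:slack} shows that
\[
2W_0+2\Pi_1\ge\sum_{m=1}^Mc_mW_m-\sum_jt_jT_j .
\]
By Lemma~\ref{lem:two}, $\LL\ge1-\frac{16}{21}-\vartheta(\frac9{20}+\frac2{1000})+(1-\vartheta)H'$. As $\vartheta\to\frac12$ and $\frac{11}{840}-\frac1{1000}>\frac1{100}$, this proves the theorem.
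\end{proof}

\section{The gas on the sphere}

In this section $n$ is large and $q=2n-2$. Constants do not depend on $n$. A symmetric polynomial that vanishes on the diagonals is divisible by the Laughlin polynomial, which has degree $q$ in each variable. Hence $\ker H$ is spanned by the normalized Laughlin polynomial $\Psi$. The corresponding probability measure is
\begin{equation}\label{eq:sphere}
d\PP_n\propto\prod_{i<j}|z_i-z_j|^4\prod_{j=1}^n(1+|z_j|^2)^{-2n}dA(z_j).
\end{equation}
Its correlation functions with respect to $dx$ are $R_k(\mathbf x)=\|b_{\mathbf x}\Psi\|^2$, where $b_{\mathbf x}=b(x_1)\cdots b(x_k)$.

Let $d(x,y)$ be the distance for the metric $\sqrt q\,|dz|/(1+|z|^2)$, and let $D(x,r)$ be the open discs for this metric. They have $dx$-measure at most $2r^2$. The kernel $K(x,y)=\langle k_x,k_y\rangle$ satisfies
\begin{equation}\label{eq:K}
|K(x,y)|=\cos^q\big(d(x,y)/\sqrt q\big)\le e^{-d(x,y)^2/2}.
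\end{equation}

\subsection{Decay of correlations}
For $\Phi\in\KK\otimes\Sym^{n-2}\HH$, let $\Phi(z)\in\Sym^{n-2}\HH$ be its partial inner product with $e_0^z$. In the same way, an operator $\mathcal Y$ on this space has an operator-valued kernel $\mathcal Y(z,w)$. By \eqref{eq:res}, inner products and compositions are computed by integration against $\vartheta^{-1}dz$. We call an operator $Y$ on $\KK\otimes\HH$ \emph{$\eta$-local} if
\[
|\langle e_0^z\otimes k_x,Y(e_0^w\otimes k_y)\rangle|\le\eta\,e^{-d(z,w)-d(z,x)-d(w,y)} .
\]

\begin{lem}\label{lem:local}
If $Y$ is $\eta$-local, then $\mathcal Y=B^{-1/2}\widehat YB^{-1/2}$ satisfies $\|\mathcal Y(z,w)\|\le C\eta\,e^{-d(z,w)}$ and $\|\mathcal Y\|\le C\eta$. The operators $W_0$ and $\Pi_1$ are $C$-local.
\end{lem}

\begin{proof}
We have
\[
\widehat Y(z,w)=\iint\langle e_0^z\otimes k_x,Y(e_0^w\otimes k_y)\rangle\,b(x)^*b(y)\,dx\,dy .
\]
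For $\Theta\in\Sym^{n-2}\HH$, the Cauchy--Schwarz inequality, \eqref{eq:pauli} and \eqref{eq:Hlocal} give
\[
\Big(\int e^{-d(z,x)}\|b(x)\Theta\|\,dx\Big)^2\le C\int e^{-d(z,x)}\langle\Theta,N(x)\Theta\rangle\,dx\le C\langle\Theta,B\Theta\rangle .
\]
This proves the kernel bound, and the norm bound follows by Schur's test.

The matrix element of $W_0$ is $K(z,w)K(z,y)K(x,w)$. So $W_0$ is $C$-local by \eqref{eq:K} and the inequality
\begin{equation}\label{eq:tri}
d(z,w)+d(z,x)+d(w,y)\le3d(z,w)+d(z,y)+d(x,w).
\end{equation}
By Schur's lemma, $\Pi_1=\frac{3q-1}{q+1}\int\proj{\chi^u}\,du$, where $\chi^u$ is the rotation to $u$ of a unit vector $\chi$ of degree one. Evaluating this linear polynomial gives $|\langle e_0^z\otimes k_x,\chi^u\rangle|\le Ce^{-(d(z,u)^2+d(x,u)^2)/4}$. Hence $\Pi_1$ is $C$-local as well.
\end{proof}

\begin{thm}\label{thm:decay}
We have $R_k\le1$, and there is $c>0$ such that
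\[
|R_{k+l}(\mathbf x,\mathbf y)-R_k(\mathbf x)R_l(\mathbf y)|\le C_{k,l}\exp\big(-c\min_{i,j}d(x_i,y_j)\big).
\]
\end{thm}

\begin{proof}
Call a vector a zero mode if it is annihilated by all $b(z)^2$. The operator $b(x)$ maps zero modes to zero modes, and by \eqref{eq:pauli} it does not increase their norm. In particular $R_k\le1$.

Put $\Psi_{\mathbf x}=b_{\mathbf x}^*b_{\mathbf x}\Psi$. Moving annihilation operators to the right by means of $[b(x),b(y)^*]=K(x,y)$, we find that
\begin{gather}
|\langle\Psi_{\mathbf x},\Psi_{\mathbf y}\rangle-R_{k+l}(\mathbf x,\mathbf y)|\le C_{k,l}\max_{i,j}|K(x_i,y_j)|,\label{eq:w1}\\
\|(A\Psi_{\mathbf x})(z)\|=2^{-1/2}\big\|[b(z)^2,b_{\mathbf x}^*]\,b_{\mathbf x}\Psi\big\|\le C_k\max_i|K(z,x_i)|.\label{eq:w2}
\end{gather}
The vector $\Psi_{\mathbf y}-R_l(\mathbf y)\Psi$ is orthogonal to $\ker H$, so it equals $H\Xi$ for some $\Xi$. By Lemma~\ref{lem:inter} we have $\LL A\Xi=A\Psi_{\mathbf y}$, and thus
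\begin{equation}\label{eq:cov}
\langle\Psi_{\mathbf x},\Psi_{\mathbf y}\rangle-R_k(\mathbf x)R_l(\mathbf y)=\langle A\Psi_{\mathbf x},A\Xi\rangle=\langle A\Psi_{\mathbf x},\LL^{-1}A\Psi_{\mathbf y}\rangle .
\end{equation}

Let $\mathcal M=B^{-1/2}\LL B^{-1/2}$. By Theorem~\ref{thm:coercive} and Lemma~\ref{lem:local}, we have $\frac1{100}\le\mathcal M\le C_0$ and $\|\mathcal M(z,w)\|\le Ce^{-d(z,w)}$. So $\mathcal N=1-\mathcal M/C_0$ satisfies
\[
\|\mathcal N^j(z,w)\|\le\min\big\{(1-\tfrac1{100C_0})^j,\ C^{j+1}e^{-d(z,w)/2}\big\}.
\]
Summing the series $\mathcal M^{-1}=C_0^{-1}\sum_j\mathcal N^j$ gives $\|\mathcal M^{-1}(z,w)\|\le Ce^{-c\,d(z,w)}$. The same bound holds for $\LL^{-1}$, since $B\ge1$ acts only on the second factor. We insert it in \eqref{eq:cov} and use \eqref{eq:w1} and \eqref{eq:w2}.
\end{proof}

The case $k=l=1$ and Schur's test show that, for bounded complex-valued $f$,
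\begin{equation}\label{eq:var}
\operatorname{Var}_{\PP_n}\sum_jf(z_j)\le Cn\int\frac{|f|^2\,dA}{(1+|z|^2)^2}.
\end{equation}

\subsection{Absence of zeros and concentration}
For a complex measure $\nu$ on the sphere, put $\|\nu\|=\sup_x|\nu|(D(x,1))$ and
\[
Z(\nu)=\int|\langle k_{x_1}\otimes\dots\otimes k_{x_n},\Psi\rangle|^2\prod_{j=1}^n\big(dx_j+d\nu(x_j)\big).
\]
In particular, $Z(f\,dx)=\E\prod_j(1+f(z_j))$.

\begin{thm}\label{thm:LY}
There is $\epsilon_0\in(0,1)$, independent of $n$, such that $Z(\nu)\ne0$ whenever $\|\nu\|\le\epsilon_0$.
\end{thm}

\begin{proof}
Let $G=1+\int\proj{k_x}\,d\nu(x)$, so that $Z(\nu)=\langle\Psi,G^{\otimes n}\Psi\rangle$. By \eqref{eq:K}, we have $\int|K(z,x)|e^{3d(z,x)}d|\nu|(x)\le C\|\nu\|$. For small $\|\nu\|$, the Neumann series therefore shows that $U=G^{-1}$ exists, and that $U(x,y)=\langle k_x,Uk_y\rangle$ satisfies
\begin{equation}\label{eq:U}
|U(x,y)-K(x,y)|\le C\|\nu\|\,e^{-3d(x,y)} .
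\end{equation}
In particular, $E=U\otimes U-1$ has norm at most $C\|\nu\|$.

Suppose that $Z(\nu)=0$. Then $G^{\otimes n}\Psi$ is orthogonal to $\ker H$, so $G^{\otimes n}\Psi=H\Xi$ with $\Xi$ symmetric. Apply $J_0^*(U\otimes U)$ in the first two variables. The left-hand side is annihilated, because $J_0^*\Psi=0$. By \eqref{eq:split}, the vector $\Phi=A\Xi$ thus satisfies
\begin{equation}\label{eq:null}
\LL\Phi+(J_0^*EJ_0\otimes B)\Phi+2\widehat Y\Phi=0,\qquad Y=(J_0^*E\otimes1)\,\tau_{23}\,(J_0\otimes1).
\end{equation}
The matrix element of $Y$ is $\big(U(z,w)U(z,y)-K(z,w)K(z,y)\big)K(x,w)$. By \eqref{eq:U} and \eqref{eq:tri}, $Y$ is $C\|\nu\|$-local. We pair \eqref{eq:null} with $\Phi$ and use Theorem~\ref{thm:coercive} and Lemma~\ref{lem:local} to get
\[
\big(\tfrac1{100}-C\|\nu\|\big)\langle\Phi,B\Phi\rangle\le0 .
\]
For small $\|\nu\|$ this forces $\Phi=0$. But then $G^{\otimes n}\Psi=A^*\Phi=0$, although $G$ is invertible.
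\end{proof}

\begin{cor}\label{cor:conc}
Fix $r>0$. Let $(f_x)$ be a measurable family of functions, indexed by the points of the sphere, with $0\le f_x\le\frac{\epsilon_0}41_{D(x,r)}$. Put
\[
O_x=\prod_j(1-f_x(z_j)),\qquad\overline O=\frac1{q+1}\int O_x\,dx .
\]
Then $\PP_n(|\overline O-\E\overline O|\ge\eta)\le2e^{-c\eta^2n}$ for all $\eta>0$, where $c>0$ depends only on $r$.
\end{cor}

\begin{proof}
Choose $M\ge cn$ points $y_1,\dots,y_M$ with mutual distances at least $2r+2$. Put $D_a=D(y_a,r)$ and $\nu_a=f_{y_a}dx$. Then $\|\nu_a\|\le\epsilon_0/2$, and a unit disc meets at most one $D_a$. For complex $\lambda$ with $|\lambda|\le\lambda_0=\frac12e^{-r^2}$, define
\[
Z_0=Z,\qquad Z_a(\nu)=Z_{a-1}(\nu)+\lambda Z_{a-1}(\nu-\nu_a).
\]
We claim that $Z_a(\nu)\ne0$ if $\|\nu\|\le\epsilon_0$ and $\nu$ is carried by $D_{a+1}\cup\dots\cup D_M$.

For $a=0$ this is Theorem~\ref{thm:LY}. Assume the claim for $a-1$, and let $\nu$ be as in the claim for $a$. For $s\in[0,1]$ and $x\in D_a$, the function
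\[
t\mapsto Z_{a-1}(\nu-s\nu_a+t\delta_x)
\]
is affine, since $\Psi$ vanishes on the diagonals. By the induction hypothesis it has no zero in $|t|\le\epsilon_0/2$. Its logarithmic derivative at $0$ therefore has modulus at most $2/\epsilon_0$. Integrating against $d\nu_a(x)$ gives
\[
\Big|\frac d{ds}\log Z_{a-1}(\nu-s\nu_a)\Big|\le\frac2{\epsilon_0}\,\nu_a(D_a)\le r^2 .
\]
Hence $|Z_{a-1}(\nu-\nu_a)|\le e^{r^2}|Z_{a-1}(\nu)|$, and the claim follows.

We have shown that the polynomial $Z_M(0)=\E\prod_a(1+\lambda O_{y_a})$ has no zeros in $|\lambda|\le\lambda_0$. Its degree is at most $M$. Factoring it, we obtain for real $|\lambda|\le\lambda_0/2$ that
\[
\log\E\prod_a(1+\lambda O_{y_a})\le\lambda\sum_a\E O_{y_a}+M\lambda^2/\lambda_0^2 .
\]
Since $0\le O_x\le1$ and $\log(1+t)\ge t-t^2$ for $|t|\le\frac12$, it follows that
\[
\E\exp\Big(\lambda\sum_a(O_{y_a}-\E O_{y_a})\Big)\le e^{CM\lambda^2}.
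\]
This holds for every rotation of the set $\{y_a\}$. Averaging over rotations and using Jensen's inequality gives $\E\exp(\lambda M(\overline O-\E\overline O))\le e^{CM\lambda^2}$. As we may assume that $\eta\le1$, Markov's inequality completes the proof.
\end{proof}

\subsection{Comparison with a planar gas}
Let $\epsilon>0$ be small, and suppose that $n'=(1-\epsilon)n$ is an integer. Let $\PP'$ be the gas \eqref{eq:gas} with $n'$ particles in the potential
\[
Q_\epsilon(z)=(1-\epsilon)^{-1}\log(1+|z|^2).
\]
This potential satisfies the standing assumptions, and its droplet is the disc $|z|^2\le(1-\epsilon)/\epsilon$. The one-particle weight is the same as in \eqref{eq:sphere}.

\begin{lem}\label{lem:compare}
There is an absolute constant $C$ such that, for fixed small $\epsilon$ and large $n$, the law of $(z_1,\dots,z_{n'})$ under $\PP_n$ is at least $e^{-C\sqrt\epsilon\,n}\,\PP'$.
\end{lem}

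\begin{proof}
Put $I=\sum_{i\le n'<j}\log|1-z_i/z_j|$. Then $\PP_n=\varkappa\,e^{4I}\,\PP'\otimes\PP''$, where $\PP''$ is a rotation invariant probability measure for the last $\epsilon n$ particles, and $\varkappa=\E e^{-4I}$. The mean of $I$ over simultaneous rotations of these particles is $\sum\log^+|z_i/z_j|\ge0$. By Jensen's inequality, the marginal in question is at least $\varkappa\,\PP'$.

Let $I^*$ be the value of $I$ when the particles are ordered by increasing modulus. By symmetry, $\varkappa\ge\binom n{n'}^{-1}\E e^{-4I^*}$. It thus suffices to show that $I^*\le C\sqrt\epsilon\,n$ with probability at least $\frac12$.

The expected number of particles in $|z|>r$ is $n/(1+r^2)$. Choose $r_1<r_2$ so that these numbers are $\epsilon n\pm C_1\sqrt{\epsilon n}$. Both radii are comparable to $\epsilon^{-1/2}$. If the absolute constant $C_1$ is large, then by \eqref{eq:var} the following holds with probability at least $\frac34$. There are at most $n'$ particles in $|z|<r_1$, there are at most $\epsilon n$ in $|z|>r_2$, and the number $L$ of particles in between is at most $4C_1\sqrt{\epsilon n}$. Put
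\[
p_k=\sum_{|z_j|<r_1}(z_j/r_1)^k,\qquad p_k'=\sum_{|z_j|>r_2}(r_2/z_j)^k .
\]
On the above event, expanding the logarithm in a power series gives
\begin{equation}\label{eq:I}
I^*\le\sum_{k\ge1}\frac{|p_k||p_k'|}k+L\sum_{k\ge1}\frac{|p_k|+|p_k'|}k+L^2\log2 .
\end{equation}
The variables $p_k$ and $p_k'$ have mean zero. From \eqref{eq:var} and $(1+|z|^2)^2\ge|z|^3$ we get $\E|p_k|^2+\E|p_k'|^2\le C\sqrt\epsilon\,n/k$. The two series in \eqref{eq:I} therefore have expectations at most $C\sqrt\epsilon\,n$ and $C\sqrt n$. Markov's inequality finishes the proof.
\end{proof}

\section{General potentials}

For a point process $P$ and a function $f\in C_c(\C)$ with $0\le f\le1$, we write $\GG_P(f)=\E_P\prod_j(1-f(\zeta_j))$. The values of $\GG_P$ on smooth $f\le\epsilon_0/4$ determine $P$. Indeed, they determine the Laplace transforms $\E_Pe^{-t\sum h(\zeta_j)}$, $0\le h\in C_c^\infty$, for small $t>0$, and hence for all $t>0$ by analyticity.

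\subsection{Large deviations and fluctuations}
We recall the results that we need from the general theory. They are valid for every fixed $\beta>0$ under our standing assumptions. The first consists of two consequences of the large deviation principles \cite[Theorem 1]{LS} and \cite[Theorem 3]{AS}, see also \cite{SeL}.

\begin{thm}\label{thm:LDP}
The functional $\mathcal F_4$ has a minimizer, and the following hold.
\begin{enumerate}[label=\textup{(\roman*)},leftmargin=1cm]
\item Suppose that $S$ is a disc containing the unit disc $\D$. For every minimizer $P$, every $f$ as above and every $\eta>0$, the event
\[
\Big|\int_\D\prod_j\Big(1-f\big(\sqrt{n\Delta Q(x)}\,(z_j-x)\big)\Big)d\sigma(x)-\sigma(\D)\,\GG_P(f)\Big|<\eta
\]
has probability $e^{-o(n)}$.
\item Let $z_0\in\operatorname{Int}S$, and let $L_n\to\infty$ with $L_n\le\log n$. Consider the empirical distribution of the translates of the configuration \eqref{eq:rescale} by the vectors of the centered square of side $L_n$. With probability tending to one, it lies in any given neighborhood of the set of minimizers.
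\end{enumerate}
\end{thm}

Part (i) is the large deviation lower bound at a zero of the rate function, and part (ii) follows from the local upper bound.

Now fix $z_0\in\operatorname{Int}S$. In the coordinates \eqref{eq:rescale}, let $\varrho\,dA$ be the image of $n\sigma$. Then $\varrho\to1$ locally uniformly, together with all derivatives. Let $\xi=\sum_j\delta_{\zeta_j}-\varrho\,dA$, and let $\mathcal D_n=\D(0,c_0\sqrt n)$ be the image of a small fixed disc about $z_0$.

\begin{thm}\label{thm:fluct}
The following bounds hold uniformly for large $n$.
\begin{enumerate}[label=\textup{(\alph*)},leftmargin=1cm]
\item The number of particles in a unit disc in $\mathcal D_n$ has bounded moments of every order.
\item If $h$ is supported in a disc of radius $r\ge1$ in $\mathcal D_n$, and $|\nabla^jh|\le r^{-j}$ for $0\le j\le4$, then $\E|\int h\,d\xi|^2\le C$.
\item If $|h|\le1$ and $|\nabla h|\le n^{-1/2}$ on $\C$, then $\E|\int h\,d\xi|^2\le Cn$.
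\end{enumerate}
\end{thm}

Part (a) is contained in \cite[Theorem 1]{AS}. Part (b) is the two-dimensional fluctuation bound of \cite{Se}. It is stated there for the thermal equilibrium measure, whose density differs from that of $\sigma$ by $O(1/n)$ in the bulk. Part (c) is the standard consequence of the next-order energy bound \cite{SS,SeL}.

\subsection{Proof of Theorem \ref{thm:fluid}}
Under $\PP_n$, the $k$-point function of $\{\sqrt n\,z_j\}$ with respect to $dA$ is at most $2^k$. We may therefore define $\mathbf P$ as a limit of these processes along a subsequence of the factorials $n=1!,2!,\dots$. It is rotation invariant. The correlation functions converge weak-$*$, so Theorem~\ref{thm:decay} gives the asserted decay for almost all $(\mathbf x,\mathbf y)$. In Section~\ref{s:final} we show that $\mathbf P$ is the limit in Theorem~\ref{thm:univ} and that the $\mathbf R_k$ are continuous.

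Let $P$ be any minimizer of $\mathcal F_4$. We must show that $P=\mathbf P$. Fix $f\in C_c^\infty(\C)$ with $0\le f\le\epsilon_0/4$, and put
\[
f_x(z)=f\Big(\frac{\sqrt n\,(z-x)}{1+|x|^2}\Big)\quad(x\in\D),\qquad f_x=0\quad(x\notin\D).
\]
Corollary~\ref{cor:conc} applies to this family, for some $r$ depending on $f$, and
\[
\overline O=\frac12+\int_\D O_x\,\frac{dA(x)}{(1+|x|^2)^2}.
\]
The rotation $z\mapsto(z+x)/(1-\bar xz)$ preserves $\PP_n$ and has derivative $1+|x|^2$ at the origin. Hence $\E O_x-\E O_0\to0$ uniformly for $x\in\D$. Along our subsequence we get
\begin{equation}\label{eq:mean}
\E\overline O\to\tfrac12+\tfrac12\GG_{\mathbf P}(f).
\end{equation}

Let $\epsilon$ be the reciprocal of a large integer, so that $n'=(1-\epsilon)n$ is eventually an integer. Note that $n'\Delta Q_\epsilon(x)=n(1+|x|^2)^{-2}$. By Theorem~\ref{thm:LDP}(i), the quantity $\overline O$, computed for the gas $\PP'$, is within $\epsilon$ of $\frac12+\frac12\GG_P(f)$ with probability $e^{-o(n)}$. Adding one particle changes $\overline O$ by at most $2r^2/(q+1)$, so adding $\epsilon n$ particles changes it by $O(\epsilon)$. Lemma~\ref{lem:compare} gives
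\[
\PP_n\big(|\overline O-\tfrac12-\tfrac12\GG_P(f)|\le C\epsilon\big)\ge e^{-C\sqrt\epsilon\,n}
\]
for large $n$, with $C$ independent of $\epsilon$. Comparing this with Corollary~\ref{cor:conc} and \eqref{eq:mean}, we find that $|\GG_P(f)-\GG_{\mathbf P}(f)|\le C\epsilon^{1/4}$. Letting $\epsilon\to0$ shows that $P=\mathbf P$.\hfill$\square$

\subsection{Translation invariance}
For a constant background, the next lemma is due to Lebl\'e \cite{Le}. We use an infinitesimal version of his localized translations.

\begin{lem}\label{lem:MW}
Every limit point of the processes \eqref{eq:rescale} is translation invariant.
\end{lem}

\begin{proof}
We regard vector fields as complex-valued functions, and write
\[
[v](z,w)=\frac{v(z)-v(w)}{z-w},\qquad D_v=\sum_jv(\zeta_j)\cdot\nabla_j .
\]
Double integrals exclude the diagonal. As a function of the particles inside the droplet, the density of the gas is proportional to $\exp(2\iint\log|z-w|\,d\xi\,d\xi)$.

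Let $v$ be smooth and compactly supported in $\mathcal D_n$, with $\dv(\varrho v)=0$. Moving the particles along the flow of $v$ then pushes $\xi$ forward. Integration by parts gives
\begin{equation}\label{eq:ibp}
\E[D_vX]=\E[Xs_v],\qquad s_v=-2\re\iint[v]\,d\xi\,d\xi-\sum_j\dv v(\zeta_j),
\end{equation}
for observables $X$ with $X$ and $D_vX$ bounded. If $u$ is a second such field, then
\begin{equation}\label{eq:fisher}
\E[s_us_v]=\E[D_us_v]=-2\re\E\iint\kappa_{u,v}\,d\xi\,d\xi-\E\sum_j(u\cdot\nabla\dv v)(\zeta_j),
\end{equation}
where $\kappa_{u,v}=[(u\cdot\nabla)v]-[u][v]$.

We first estimate the double integral for arbitrary smooth $u,v$ supported in $\D(0,2L)$, where $L\ge1$ is fixed and $n$ is large. Suppose that $|\nabla^ju|$ and $|\nabla^jv|$ are at most $C_jL^{-j}$ for all $j\ge0$. We claim that
\begin{equation}\label{eq:bilinear}
\E\Big|\iint\kappa_{u,v}\,d\xi\,d\xi\Big|\le C,
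\end{equation}
where $C$ depends on finitely many $C_j$ but not on $L$.

Say that a kernel has \emph{size} $\alpha$ if it is supported in a product of two discs of radii $r,r'\ge1$, whose doubles lie in $\mathcal D_n$, and its derivatives of order $(i,j)$ are $O(\alpha r^{-i}r'^{-j})$. A Fourier expansion writes such a kernel as a rapidly convergent sum of tensor products. By Theorem~\ref{thm:fluct}(b) and the Cauchy--Schwarz inequality, its integral against $\xi\otimes\xi$ is $O(\alpha)$ in $L^1$. We cut $\kappa_{u,v}$ into the following pieces by smooth partitions of unity.
\begin{itemize}[leftmargin=.8cm]
\item The part where $|z-w|\lesssim1$ is $O(L^{-2})$, and is carried by $O(L^2)$ products of unit discs. By (a) it contributes $O(1)$.
\item For dyadic $1\le r\lesssim L$, the part where $|z-w|\asymp r$ is a sum of $O(L^2/r^2)$ kernels of size $L^{-2}$. It contributes $O(r^{-2})$.
\item In what remains, one variable, say $z$, lies in $\D(0,2L)$, while $|w|\ge4L$. For dyadic $r$ up to a small multiple of $\sqrt n$, the part where $|w|\asymp r$ has size $(Lr)^{-1}$.
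\item In the part where $|w|\gtrsim\sqrt n$, we expand in powers of $z/w$. By (b) and (c), it contributes $O((L\sqrt n)^{-1}\sqrt n)=O(L^{-1})$.
\end{itemize}
Summing these bounds proves \eqref{eq:bilinear}.

Fix a unit vector $e$ and a smooth divergence-free field $v$ which is supported in $\D(0,2)$ and equals $e$ on $\D$. Put $v_L=v(\cdot/L)$. If $L'\ge8L$, then $(v_L\cdot\nabla)v_{L'}=0$. Up to symmetry, $\kappa_{v_L,v_{L'}}$ is then supported where $|z|\le2L$ and $|w|\ge L'$, and there it equals
\[
-\frac{v_L(z)\,(e-v_{L'}(w))}{(z-w)^2}.
\]
Only the last two kinds of pieces occur, with $r^{-2}$ in place of $(Lr)^{-1}$. For this pair of fields, the left-hand side of \eqref{eq:bilinear} is thus at most $CL'^{-2}+o(1)$.

The fields $\tilde v_L=v_L/\varrho$ are admissible in \eqref{eq:ibp}. For fixed $L$ they converge to $v_L$ with all derivatives. So the last term in \eqref{eq:fisher} tends to zero by (a). By \eqref{eq:bilinear} and bilinearity, we may also drop the tildes in the first term at a cost $o(1)$. Take $L_j=8^jL_0$ and $V=\frac1J\sum_{j=1}^J\tilde v_{L_j}$, where $L_0\ge1$. We obtain
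\[
\limsup_{n\to\infty}\E s_V^2\le\frac C{J^2}\Big(J+\sum_{i<j}L_j^{-2}\Big)\le\frac CJ .
\]

Let $X=\prod_j(1-f(\zeta_j))$, where $0\le f\le1$ is smooth and supported in $\D(0,L_0)$. Since $V\to e$ uniformly on this disc, \eqref{eq:ibp} gives $\limsup_n|\E D_eX|\le CJ^{-1/2}$. As $J$ is arbitrary, (a) shows that $\E_PD_eX=0$ for every limit point $P$. This applies to all translates of $f$, so $\GG_P(f(\cdot+te))$ does not depend on $t$.
\end{proof}

\subsection{Proof of Theorem \ref{thm:univ}}\label{s:final}
By Theorem~\ref{thm:fluct}(a), the processes \eqref{eq:rescale} form a tight family. Suppose that they converge to $P$ along a subsequence, and fix a test function $f$. By Lemma~\ref{lem:MW} we have, for each fixed $L$,
\[
\E\,\frac1{L^2}\int_{[-L/2,L/2]^2}\prod_j\big(1-f(\zeta_j-x-iy)\big)\,dx\,dy\longrightarrow\GG_P(f).
\]
By a diagonal argument, the same holds with $L=L_n$ for some $L_n\to\infty$ with $L_n\le\log n$. Since $\mathbf P$ is the only minimizer, Theorem~\ref{thm:LDP}(ii) shows that the limit is then $\GG_{\mathbf P}(f)$. Hence $P=\mathbf P$, and the whole sequence converges in law.

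By (a), the correlation functions $R_{n,k}$ of \eqref{eq:rescale} converge to $\mathbf R_k$ as measures. Taylor's formula gives $nQ(z)=|\zeta|^2+\re h_n(\zeta)+o(1)$ locally uniformly, where $h_n$ is a polynomial in $\zeta$. Since the interaction is the squared modulus of a polynomial, it follows that
\[
R_{n,k}(\zeta_1,\dots,\zeta_k)=(1+o(1))\,e^{-2\sum|\zeta_j|^2}\,\|\Theta_n(\zeta_1,\dots,\zeta_k)\|^2,
\]
where $\Theta_n$ is entire, with values in an $L^2$-space of functions of the other particles. The functions $\|\Theta_n\|^2$ are locally bounded in $L^1$. By the Cauchy estimates, they are locally bounded and equicontinuous. Thus $\mathbf R_k$ is continuous and the convergence is locally uniform.\hfill$\square$

\end{document}
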